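\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[a4paper,margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathbb U}
\newcommand{\CS}{\mathcal S}
\newcommand{\CR}{\mathcal R}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cut}[2]{\|#1\|_{\square(#2)}}
\newcommand{\gow}[2]{\|#1\|_{U(#2)}}

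\begin{document}

\title[Factorizations of consecutive integers]{Independence of the factorizations of consecutive integers and Furstenberg systems of $\Omega$-iterates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega(n)$ be the number of prime factors of $n$. We prove that arbitrary bounded functions of $\Omega(n)$ and of the large prime factors of $n$ are asymptotically independent along any number of consecutive integers, at almost all scales. We deduce that for every point $y$ of a uniquely ergodic system the sequence $(g(S^{\Omega(n)}y))$ is modeled by a Bernoulli system, and that logarithmic multiple ergodic averages with iterates $\Omega(n+h_j)$ converge without commutativity or entropy assumptions. We also prove, in logarithmic density, the conjecture of De Koninck and Doyon on the largest prime factors of consecutive integers. The main step transfers Gowers uniformity from intervals of polynomial length to intervals of bounded length.
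\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
The frequencies of the blocks of a bounded sequence are described by stationary processes, its Furstenberg systems. For a typical orbit $(g(S^ny))$ of an ergodic system these only reproduce a factor of that system. Frantzikinakis \cite{F} showed that sampling the orbit at the times $[n^a]$, $a\notin\Z$, has a drastic effect. The systems that arise are strongly stationary, hence assembled from nilsystems and Bernoulli systems, and this gives a mean ergodic theorem for two transformations that need not commute. In the background of that work lies the problem of finding such models for arithmetic sequences, above all for the Liouville function $(-1)^{\Omega(n)}$. There too the structure theory goes through strong stationarity \cite{FH}, and the difficulty is to exclude the nilsystems, in particular the unipotent ones that \cite{F} attaches to Hardy field sequences.

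In this article we exclude them for a class of sequences much wider than the Liouville function. It contains $(g(S^{\Omega(n)}y))$ for every system, every bounded $g$ and every point, as well as arbitrary functions of the large prime factors of $n$. The model is always a Bernoulli system, possibly with a slowly drifting marginal.

\subsection{Definitions and notation}
We write $[W]=\{1,\dots,\lfloor W\rfloor\}$, $\U$ for the closed unit disc, $\E$ for averages, and $\E^{\log}_{n\le X}a(n)=\frac1{\log X}\sum_{n\le X}a(n)/n$. The letter $p$ denotes a prime, $P^+(n)$ is the largest prime factor of $n$, and $\Omega(n)$ counts prime factors with multiplicity. The \emph{Furstenberg system} of $a\colon\N\to\U$ along an infinite set $E\subset\N$ is the shift $\sigma$ on $\U^\Z$ with the measure $\lim_{N\in E}\E_{n\le N}\delta_{\sigma^na}$, if this limit exists.

\begin{definition}
A function $F\colon\N\to\U$ is \emph{$y$-blind} if $F(pn)=F(p'n)$ for all $n\in\N$ and all primes $p,p'\le y$.
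\end{definition}

Equivalently, $F(n)$ is an arbitrary function of $\Omega(n)$ and of the list of prime factors of $n$ that exceed $y$.

\subsection{Results about consecutive integers}

\begin{theorem}\label{T:main}
Let $\theta>0$, $q\in\N$, and let $h_1,\dots,h_m$ be distinct non-negative integers. Then
$$
\lim_{X\to\infty}\ \sup_{F_1,\dots,F_m}\ \E^{\log}_{N\le X}\Big|\E_{n\le N}\prod_{j=1}^mF_j(qn+h_j)-\prod_{j=1}^m\E_{n\le N}F_j(n)\Big|=0,
$$
where the supremum is over all $X^\theta$-blind functions $F_j\colon\N\to\U$.
\end{theorem}

\begin{remarks}
$\bullet$ No multiplicativity is assumed, and the functions may depend on $X$. For instance, if $A_1,\dots,A_m$ are arbitrary sets, then the events $(\Omega(n+j),P^+(n+j))\in A_j$ are asymptotically independent at almost all scales, since $P^+(n)>X^\theta$ for most $n$ when $\theta$ is small.

$\bullet$ The choice $F_j=(-1)^\Omega$ gives the logarithmic Chowla conjecture. We know no way to deduce Theorem~\ref{T:main} from the conjectures of Chowla and Elliott. Expanding a bounded function of $\Omega(n)$ into multiplicative functions costs a power of $\log\log X$. Multiplicative functions that see only the large primes are at bounded pretentious distance from $1$, so Elliott's conjecture says nothing about them.
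\end{remarks}

\begin{corollary}\label{C:P}
Let $a_1,\dots,a_m\in(0,1)$ and let $\rho$ be Dickman's function. The set of $n$ with $P^+(n+j)\le n^{a_j}$ for $j=1,\dots,m$ has logarithmic density $\prod_j\rho(1/a_j)$. Each of the $m!$ orderings of $P^+(n+1),\dots,P^+(n+m)$ occurs with logarithmic density $1/m!$.
\end{corollary}

With natural density these statements were conjectured by Erd\H os and Pomerance \cite{EP} for $m=2$, and the second one by De Koninck and Doyon \cite{DD} for all $m$. The case $m=2$ of the corollary is due to Ter\"av\"ainen \cite{Te}; see also \cite{TT2}. For longer strings, positive density was known for some patterns \cite{TT3}.

\subsection{Results about $\Omega$-iterates}

\begin{corollary}\label{C:F}
Let $(Y,S)$ be uniquely ergodic with invariant measure $\nu$, let $g\colon Y\to\U$ be continuous, and let $y\in Y$. Along a set of scales of logarithmic density $1$, the Furstenberg system of $(g(S^{\Omega(n)}y))$ is the Bernoulli system with marginal $g_*\nu$.
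\end{corollary}

\begin{corollary}\label{C:T}
Let $S_1,\dots,S_m$ be arbitrary measure preserving transformations of a probability space $(Y,\nu)$, let $f_1,\dots,f_m\in L^\infty(\nu)$, and let $h_1,\dots,h_m\ge0$ be distinct. Then in $L^2(\nu)$
$$
\lim_{X\to\infty}\E^{\log}_{n\le X}\prod_{j=1}^mS_j^{\Omega(n+h_j)}f_j=\prod_{j=1}^m\E(f_j|\mathcal I_{S_j}).
$$
In particular, $\lim_X\E^{\log}_{n\le X}\,\nu\big(A\cap\bigcap_jS_j^{-\Omega(n+h_j)}A\big)\ge\nu(A)^{m+1}$ for every measurable $A$.
\end{corollary}

\begin{remarks}
$\bullet$ In contrast with the results of \cite{F} on $[n^a]$-iterates, Corollary~\ref{C:F} holds for every point, and Corollary~\ref{C:T} allows any number of transformations and positive entropy.

$\bullet$ The one-point marginal in Corollary~\ref{C:F} was found by Bergelson and Richter \cite{BR}. Logarithmic independence of two functions of $\Omega$ is due to Charamaras and Richter \cite{CR}; see \cite{Wg,WY} for further two-point and averaged results. For the Liouville function, logarithmic correlations of order two \cite{T1} and of odd order \cite{TT1} were known to vanish. Order two has been settled for ordinary averages \cite{OAI}, and even orders from four on are listed as open in \cite{Li}.
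\end{remarks}

\subsection{Method}
By Tao's entropy decrement argument \cite{T1,T2}, it is enough to show that a blind function minus its slowly varying mean is Gowers uniform on most intervals of large bounded length. For non-pretentious multiplicative functions, uniformity was known on intervals of length $X^\ve$ \cite{MRTTZ}. Against linear phases it was known on much shorter intervals \cite{Pi}, and under GRH down to $(\log X)^{\psi(X)}$ with $\psi\to\infty$ \cite{W2}. The idea of using multiplicativity to carry local structure to longer intervals comes from \cite{MRT,MRTTZ} and from Walsh's pyramids \cite{W1}. In those arguments each step loses a fixed proportion of the correlation.

We pass from length $L$ to length $L^k$ with an additive loss $(\log k)^{-c}$, and these losses can be summed. The structured part $u$ of our function is nearly invariant under dilation by small primes. A polynomial filter writes it, up to a small error, as an average of dilates of a function that is structured on far longer intervals (Proposition~\ref{P:filter}). For such averages, inner products can be computed on the long intervals, even after dilation by primes much larger than $L$ (Lemma~\ref{L:sample}). So those primes can be used as if they were small. This is a physical space counterpart of the amplification in the work of Matom\"aki and Radziwi\l\l\ \cite{MR}. Intervals of polynomial length are then treated by a bilinear estimate in the spirit of \cite{GT,MSTT}.

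\subsection{Open problems}
Our method does not reach the following two refinements.

\begin{problem}
Does Theorem~\ref{T:main} hold at every large scale $N\in[X^{1/2},X]$?
\end{problem}

\begin{problem}
Are $\Omega(n+1),\dots,\Omega(n+m)$ asymptotically independent in total variation, as conjectured in \cite{CR}? Theorem~\ref{T:main} handles only test functions that are products.
\end{problem}

\section{Background on structured functions}\label{S:back}

\subsection{Conventions}
In Sections \ref{S:back}--\ref{S:long} an integer $r\ge2$ is fixed and functions are real valued, apart from nilsequences and characters. The constants $c,C,k_0$ and implied constants depend only on $r$ unless we say otherwise. Parameters $L,X,k$ vary along a sequence with $L\to\infty$,
$$
X\ge L^{10},\qquad k_0\le k\le k(L):=\exp(\log\log L/\log\log\log L),
$$
where $k$ is an integer and $k_0$ is large. A quantity is \emph{moderate} if it is at most $\exp((\log L)^{o(1)})$ in size. Thus $\log L$ and $\exp(k^C)$ are moderate, and so is $\exp((\log M)^C)$ if $M$ is. A quantity is \emph{negligible} if it is $O(1/M)$ for every moderate $M$. We write $\doteq$ and $\lesssim$ for equality and inequality up to a negligible error. All estimates are uniform over families with a common moderate bound, because they can be applied to the worst member.

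Put $\CR=(X,X^2]$ and
$$
\E^*f=\frac1{\log X}\sum_n\frac{f(n)}n,\qquad \ip fg=\E^*fg,\qquad \|f\|=\ip ff^{1/2}.
$$
Whenever a function is considered on windows of length $W$, it will be supported in an interval $[Y,YX^3]$ with $Y\ge\max(X^{1/2},L^{1/8}W)$ and $\log Y/\log X$ moderate. Averages are understood over this interval, which has bounded mass. Shifts by $O(W)$ then change $\E^*$ negligibly.

Let $V_df(n)=f(dn)$. Its adjoint is $V_d^*f(n)=d\one_{d|n}f(n/d)$. For a probability measure $\mu$ on $\N$ let $T_\mu=\E_{d\sim\mu}V_d$ and $w_\mu=T_\mu^*1$. A \emph{prime measure} $\pi$ gives mass $1/(\CL p)$ to each prime in a set with $\sum1/p=\CL$. If that set is $(P,2P]$ we write $\pi_P$ and $T_P$. Since $V_dV_e^*=V_e^*V_d$ for coprime $d,e$, expanding the square gives
\begin{equation}\label{E:noise}
\|T_\pi^*f\|^2\le\|T_\pi f\|^2+\|f\|^2/\CL.
\end{equation}
If the primes are at most $X^{1/10}$, the Tur\'an--Kubilius inequality gives
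\begin{equation}\label{E:TK}
\|(w_\pi-1)\one_\CR\|^2\ll1/\CL.
\end{equation}

Call an integer \emph{rough} if it is at most $L^{k^5}$ and has no prime factor up to $z:=L^{1/k^2}$. In particular $1$ is rough. Let $w(n)$ count the rough divisors of $n$, and $\omega(n)$ the rough prime divisors. Then $w\le(\omega+1)^{k^7}$, while $\E^*2^\omega$ is moderate. Hence $B=(\log L)^{k^7}$ is moderate and satisfies
\begin{equation}\label{E:w}
\E^*w^C\one_{w>B}\doteq0\quad\text{for every fixed }C.
\end{equation}
A probability measure $\mu$ on rough numbers is \emph{admissible} if $\max_dd\mu(d)$ is moderate. Then $w_\mu$ is at most a moderate multiple of $w$, and two independent samples from admissible measures are coprime except with negligible probability. All prime measures used before Lemma~\ref{L:one} are admissible, as are their multiplicative convolution powers that we use.

\subsection{Local norms}
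A \emph{cylinder product} on $A_1\times\dots\times A_j$ is a product $b_1\cdots b_j$ with $|b_i|\le1$ and $b_i$ independent of the $i$-th variable. The \emph{cut norm} of a function $y$ on this set is the supremum of $\E\,yb_1\cdots b_j$. Its \emph{box norm} is $(\E_{h^0,h^1}\prod_{\omega\in\{0,1\}^j}y(h_1^{\omega_1},\dots,h_j^{\omega_j}))^{1/2^j}$.

Consider $f(n+h_1+\dots+h_r)$ as a function of $h\in[W]^r$. Let $\cut fW$ be the $\E^*_n$-average of its cut norm, and $\gow fW$ the $L^{2^r}(\E^*_n)$-norm of its box norm. Both are norms. The Gowers--Cauchy--Schwarz inequality gives $\cut fW\ll\gow fW$, and for bounded $f$ and $W'\le W$,
\begin{equation}\label{E:norms}
\gow fW^{2^r}\ll\cut fW,\qquad \gow fW^{2^r}\lesssim\gow f{W'}^{2^r}+O(W'/W).
\end{equation}
For the last bound, shift each of the $2r$ variables by an element of $[W']$.

\begin{definition}
Call $\phi\colon\Z\to[-1,1]$ \emph{basic} if for every $n$ the function $\phi(n+h_1+\dots+h_r)$ on $[W]^r$ is a convex combination of cylinder products. Let $\CS_W(K)$ be the closed convex hull of the functions $K\phi\one_I$ with $\phi$ basic and $I$ an interval. A function is \emph{structured at window $W$} if it lies in $\CS_W(K)$ for a moderate $K$.
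\end{definition}

These classes grow with $K$ and shrink with $W$. Moreover $\CS_W(K)\CS_W(K')\subset\CS_W(KK')$ and $V_d\CS_W(K)\subset\CS_{W/d}(K)$. The next lemma is a variant of the decompositions in \cite{Go}.

\begin{lemma}\label{L:basic}
Let $\|f\|$ be moderate.
\begin{enumerate}
\item $2^{-r}\cut fW\lesssim\sup_{\phi\in\CS_W(1)}\ip f\phi\lesssim\cut fW$.
\item The point $\psi$ of $\CS_W(K)$ nearest to $f$ is supported in any interval that supports $f$. It satisfies $\|\psi\|^2\le\ip\psi f$, $\|f-\psi\|\le\|f\|$ and $\cut{f-\psi}W\lesssim C\|f\|^2/K$.
\item If $|f|\le\one_\CR$ and $0<\ve<1/2$, there is $b\in\CS_W(\exp(\ve^{-C}))$ with $|b|\le\one_\CR$ and $\cut{f-b}W\lesssim C\ve$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For the upper bound, average $f\phi$ over $n+h_1+\dots+h_r$. Windows containing an endpoint of $I$ are negligible. For the lower bound, let $b^{(n)}$ be an optimal cylinder product at $n$, and put $\Phi(x)=\E_hb^{(x-\sum h_i)}(h)$. Then $\ip f\Phi\doteq\cut fW$. The substitution $h=u+t$ gives
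$$
\Phi\Big(x+\sum u_i\Big)=\lfloor W\rfloor^{-r}\sum_{|t_i|<\lfloor W\rfloor}b^{(x-\sum t_i)}(u+t)\prod_i\one_{[W]}(u_i+t_i),
$$
so $2^{-r}\Phi$ is basic.

(2) The class is closed under truncation. For every $\phi$ in it, $\ip{f-\psi}\phi\le\ip{f-\psi}\psi\le\|f\|^2$. Now take $\phi=0$, or use (1).

(3) Let $\chi$ be truncation to $[-1,1]$ and let $\tilde\chi$ be its primitive vanishing at $0$. Maximize $\ip f\phi-\E^*\tilde\chi(\phi)$ over $\phi\in\CS_W(1/\ve)$ supported in $\CR$. At the maximum, $\ip{f-\chi(\phi)}{\phi'}\le\ip{f-\chi(\phi)}\phi\ll1$ for all $\phi'$ in the class. Hence $\cut{f-\chi(\phi)}W\lesssim C\ve$. Replace $\chi$ by an odd polynomial of degree $\ve^{-C}$ that is bounded by $1$ and within $\ve$ of $\chi$ on $[-1/\ve,1/\ve]$.
\end{proof}

\subsection{Nilsequences}
We follow the terminology of \cite{Le}. All nilsequences $F(g(\bx)\Gamma)$ have bounded degree and boundedly many variables. The \emph{size} of a nilsequence is the larger of its complexity and its Lipschitz norm. It is \emph{moderate} if its size is moderate and its dimension is $(\log L)^{o(1)}$.

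\begin{theorem}[Leng, Sah, Sawhney \cite{LSS}]\label{T:LSS}
Let $M\ge2$ and $M'=\exp(C(\log M)^C)$. If $|f|\le1$ and $\|f\|_{U^r(I)}\ge1/M$, then $f$ has correlation at least $1/M'$ on $I$ with a nilsequence of degree $r-1$, dimension $O((\log M)^C)$ and size at most $M'$.
\end{theorem}

Part (b) below is the main theorem of \cite{Le}. Parts (a) and (c) are the Fourier expansion and the factorization $g=\epsilon g'\gamma$ from the appendices of that paper, with $\epsilon$ and $\gamma\Gamma$ frozen on each cell.

\begin{theorem}[Leng \cite{Le}]\label{T:Leng}
Let $\Phi=F(g(\bx)\Gamma)$ have step $s\ge1$, dimension $\Delta$ and size at most $M\ge10$. Write $M'$ for quantities $M^{O(\Delta^{O(1)})}$, and let $\mathbf B$ be a box with sides at least $M'$.
\begin{enumerate}
\item[(a)] Up to a uniform error $1/M$, $\Phi$ is a sum of $M'$ nilsequences of size $M'$, each with a vertical frequency $\xi$, $|\xi|\le M'$. Those with $\xi=0$ have step less than $s$.
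\item[(b)] Suppose that $\Phi$ has vertical frequency $\xi\ne0$, $|\xi|\le M$, and $|\E_{\mathbf B}\Phi|\ge1/M$. Then there are at most $\Delta$ horizontal characters $\eta_i$ of size $M'$, with $\|\eta_i\circ g\|_{C^\infty[\mathbf B]}\le M'$, such that $\xi$ annihilates all commutators of $s$ elements of $\bigcap_i\ker\eta_i$.
\item[(c)] If $\Phi$ has vertical frequency $\xi$ and such characters exist, then $\mathbf B$ splits into $M'$ cells, on each of which $\Phi$ is within $1/M$ of a nilsequence of step less than $s$ and size $M'$. Each cell is a residue class modulo some $q\le M'$ in a sub-box whose sides are at least $1/M'$ times those of $\mathbf B$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{L:approx}
Let $\phi\in\CS_W(K)$, let $I$ be an interval of length comparable to $W$, and let $K,M$ be moderate. Then $\phi$ is within $1/M$ in $L^1(I)$ of a linear combination of moderate nilsequences whose coefficients have moderate $\ell^1$-norm. If $K,M$ are bounded, then $\phi$ is within $1/M$ in $L^2(I)$ of a single nilsequence of bounded dimension and size.
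\end{lemma}

\begin{proof}
Suppose that $|f|\le1$ and $\E_If\phi\ge1/M$. As in Lemma~\ref{L:basic}(1), the restriction of $f$ to a subinterval has local cut norms $\gg1/(KM)$, so $\|f\|_{U^r(I)}\gg(KM)^{-C}$. Thus $f$ correlates with a nilsequence by Theorem~\ref{T:LSS}, and the Hahn--Banach theorem gives the first claim. For the second, reduce to boundedly many terms by random sampling and truncate the real part to $[-K,K]$.
\end{proof}

\section{Restriction to multiples}

\begin{lemma}\label{L:typeI}
Let $\Phi$ be a moderate nilsequence on a box $\mathbf B\subset\Z^j$ with sides $N_i$. Let $\mu$ be admissible, with every $d/N_i$ negligible on its support. Then
$$
\E_{d\sim\mu}\max_{\mathbf a}\big|\E_{\mathbf B\cap(\mathbf a+d\Z^j)}\Phi-\E_{\mathbf B}\Phi\big|\doteq0.
$$
\end{lemma}

\begin{proof}
We induct on the step, writing $M_1,M_2$ for moderate quantities. By Theorem~\ref{T:Leng}(a) we may assume that $\Phi$ has a vertical frequency $\xi\ne0$. If the left side is not negligible, there are two cases. Either $|\E_{\mathbf B}\Phi|\ge1/M_1$, or for some $D\ge z/2$ there are $D/M_1$ integers $d\in(D,2D]$ such that $\Phi$ has mean of modulus at least $1/M_1$ on some $\mathbf B\cap(\mathbf a_d+d\Z^j)$.

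In the first case, (b) supplies the characters needed in (c). In the second case, apply (b) on each of these cosets. There are only moderately many possible systems of characters, so we may assume that the system is the same for all $d$. Put the origin at a corner of $\mathbf B$, take $\mathbf a_d\in[d]^j$, and let $\alpha\bx^{\mathbf i}$ be a monomial of top degree in $\eta_i\circ g$. Then $\|q\alpha d^{|\mathbf i|}\|_{\mathbb R/\Z}\le M_2d^{|\mathbf i|}\mathbf N^{-\mathbf i}$ with $q$ bounded. By \cite[Lemmas 3.3 and 3.4]{GT}, $\mathbf N^{\mathbf i}\|q'\alpha\|_{\mathbb R/\Z}$ is moderate for a moderate $q'$. Multiply by $q'$, discard this monomial, and continue downwards. We find that a moderate multiple of $\eta_i\circ g$ has moderate $C^\infty[\mathbf B]$-norm. So (c) applies in this case too.

A rough $d$ is coprime to the moduli of the cells. Hence each coset of $d\Z^j$ is distributed among the cells in the right proportions, up to negligible errors. The induction hypothesis on the cells completes the proof.
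\end{proof}

An \emph{array} at window $W$, of complexity $K$ and length $E$, is a family $\by=(y_e)$ indexed by the rough $e\le E$, with $y_e\in\CS_{W/e}(K/e)$ and $K$ moderate. We put
$$
y^{(d)}=\sum_{(e,d)=1}V_e^*y_e,\qquad y=y^{(1)}.
$$
Thus $|y^{(d)}|\le Kw$. A structured function is an array of length $1$. Let $C_0=2^{r+2}$. We call an admissible $\mu$ \emph{short for $\by$} if $L^{1/8}dE^{C_0}\le W$ on its support.

\begin{proposition}\label{P:equi}
Let $\mu$ be short for $\by$. Let $\ell_1,\dots,\ell_J$, $J\le C_0$, be possibly empty subsums of boundedly many variables $h_i$. In $\E_h$ every variable ranges over $[W]$, and in $\E'_h$ a fixed subset of them is restricted to multiples of $d$. Then
$$
\E_{d\sim\mu}\Big|\E^*_n\,d\one_{d|n}\,\E'_h\prod_iy^{(d)}(n+\ell_i)-\E^*_n\E_h\prod_iy^{(d)}(n+\ell_i)\Big|\doteq0.
$$
\end{proposition}

\begin{proof}
Split the range of $n$ into intervals of length $W$. On each resulting box, replace the factors one at a time by using Lemma~\ref{L:approx} on the functions $y_e$. At each stage choose the accuracy much finer than the reciprocals of all the moderate bounds that have appeared so far. On average over $d$, each $n+\ell_i$ has density $O(1+w_\mu)$ with respect to $\E^*$. So by \eqref{E:w} and H\"older's inequality the total error can be made smaller than $1/M$ for any given moderate $M$.

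Now expand the product, and fix the indices $e_1,\dots,e_J$ and the nilsequences. Fix also the class of $(n,h)$ modulo $e_1\cdots e_J$. On this class the summand is a constant multiple of a moderate nilsequence. For $d$ coprime to the $e_i$, the divisibility conditions select a union of cosets modulo $d$, so Lemma~\ref{L:typeI} applies. The constants have moderate total weight by \eqref{E:w}.
\end{proof}

\begin{lemma}\label{L:iso}
Let $\phi,\phi'$ be structured at window $W\ge L^{1/8}$. Let $\mu$ be admissible and supported on $d\le W/L^{1/8}$, or on $d\le X^{1/k}$. Then $\E_{d\sim\mu}\ip{V_d\phi}{V_d\phi'}\doteq\ip\phi{\phi'}$. In particular $\|T_\mu\phi\|\lesssim\|\phi\|$.
\end{lemma}

\begin{proof}
In the first case apply Proposition~\ref{P:equi} to $\phi\phi'$. In the second case the left side is $\ip{w_\mu}{\phi\phi'}$, so it suffices to show that $\gow{w_\mu-1}W\doteq0$. After expanding, we need the mean of $\prod_{\omega\in S}w_\mu(n+\sum_ih_i^{\omega_i})$ to be $\doteq\E^*1$ for each $S\subset\{0,1\}^r$. Tuples $(d_\omega)$ that are pairwise coprime give this main term by the Chinese remainder theorem, because $\prod d_\omega\le X^{1/4}$. The other tuples contribute only where two of the arguments share a rough prime. This event has measure $\ll\sum_{p\text{ rough}}p^{-1}(p^{-1}+W^{-1})\doteq0$, so \eqref{E:w} completes the proof.
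\end{proof}

Note that in the second case $d$ may be far larger than the window. In the next result it is essential that the bound does not involve the complexity.

\begin{proposition}\label{P:restrict}
Let $\bx$ be an array at window $W$ with $\|x\|\le1$, and let $\mu$ be short for $\bx$. Then
$$
\E_{d\sim\mu}\cut{V_dx^{(d)}}{W/d}\lesssim C\cut xW^c.
$$
\end{proposition}

\begin{proof}
By \eqref{E:w} we have $\E_d\|x^{(d)}-x\|^2\doteq0$. Give the pair $(d,n)$ the weight $\mu(d)d\one_{d|n}/(n\log X)$. Write $y(u)=x^{(d)}(n+u)$, $A=[W]$ and $A'=A\cap d\Z$. Let $N_j$ be the cut norm of $y(h_1+\dots+h_r)$ on $A^{r-j}\times(A')^j$. The left side of the proposition is $\E N_r$. Also $\E N_0\doteq\cut xW$, because shifts of $n$ by at most $d$ change $N_0$ negligibly on average.

Let $1/\eta$ be moderate. For $1\le j\le r$, choose $h_i^0,h_i^1$ at random in the first $r-1$ factors of $A^{r-j}\times(A')^j$, and put
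$$
\Pi(u)=\prod_{\omega\in\{0,1\}^{r-1}}y\Big(u+\sum_{i<r}h_i^{\omega_i}\Big).
$$
Call $(d,n)$ \emph{good} if the following hold.
\begin{itemize}
\item The mean squares of $y$ on $[rW]$ and on $[rW]\cap d\Z$ are at most $1/\eta$.
\item For each $j$, except with negligible probability, $\E_A\Pi\doteq\E_{A'}\Pi$ and $\E_A\Pi^2\doteq\E_{A'}\Pi^2$.
\end{itemize}
By Proposition~\ref{P:equi} the first condition fails on a set of weight $O(\eta)$. The second fails on a set of negligible weight: expand the mean square of each difference, and the proposition gives the same value for its three terms. We claim that for a good pair
\begin{equation}\label{E:swap}
N_j\ge\eta\quad\Longrightarrow\quad N_{j-1}\gg\eta^C.
\end{equation}

Consider first a function $v$ and a list $A_1,\dots,A_i$, $i\ge2$, of copies of $A$ followed by copies of $A'$. Let $|v|$ denote the cut norm of $v(h_1+\dots+h_i)$. Let $\|v\|_2^2$ be the sum of $v^2$ over $[iW]$ divided by $|A_1|$, where the sum is restricted to $d\Z$ if $A_1=A'$. Then $|v|\le\|v\|_2$. For random $h,h'\in A_1$ put $v'(u)=v(u+h)v(u+h')$, and measure $v'$ with the list $A_2,\dots,A_i$. The Cauchy--Schwarz inequality gives $\E|v'|\ge|v|^2$. Since $\E_hv(u+h)^2\le\|v\|_2^2$ for every relevant $u$, we also have $\E\|v'\|_2^2\ll\|v\|_2^4$. So if $|v|\ge\eta$ and $\|v\|_2\le1/\eta$, then by the Paley--Zygmund and Markov inequalities, with probability $\gg\eta^8$ we have $|v'|\ge\eta^2/2$ and $\|v'\|_2\ll\eta^{-6}$.

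Apply this $r-1$ times, starting from $y$. We get an event of probability $\gg\eta^C$ on which $|\E_{A'}\Pi|\gg\eta^C$ and $\E_{A'}\Pi^2\ll\eta^{-C}$. As the pair is good, we may replace $A'$ by $A$ here. Let $\chi(h^0,h^1)$ be the sign of $\E_A\Pi$ on this event and $0$ off it, so that $\E\chi\,\E_A\Pi\gg\eta^C$. Now replace by $0$ every factor of $\Pi$ with $\omega\ne0$ whose modulus exceeds $H$. By the Cauchy--Schwarz and Chebyshev inequalities this costs $O(\eta^{-C}/H)$, which is harmless for a suitable $H=C\eta^{-C'}$. Finally fix $h^1$. Each truncated factor omits some variable $h_i^0$, and $\chi$ omits $u$. Their product is therefore $H^{2^r}$ times a cylinder product. This proves \eqref{E:swap}.

Iterating \eqref{E:swap} and using $\E N_r^2\ll1$ gives $\E N_r\lesssim C\eta^{1/2}+C(\eta^{-C}\E N_0)^{1/2}$. Optimize $\eta$.
\end{proof}

\section{Lifts}

The function $T_\mu^*g$ is a structured function plus noise. We show that the structured parts behave as if dilations were commuting unitary operators.

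Let $\mu$ be admissible and supported in $[E_1,E]$, and put $W_\mu=L^{1/8}E^{C_0+2}$. For $g,g^*$ structured at window $W_\mu$, call $g^*$ a \emph{$\mu$-lift of $g$ with error $\delta$} if
$$
|\ip{g^*}\phi-\ip g{T_\mu\phi}|\lesssim\delta\|\phi\|\quad\text{for every $\phi$ structured at window $W_\mu$}.
$$
Errors always have moderate reciprocal. Testing against $g^*$, or against a difference, shows that $\|g^*\|\lesssim\|g\|+\delta$, and that two lifts differ in norm by at most the sum of their errors, up to a negligible term.

\begin{lemma}\label{L:lift}
\begin{enumerate}
\item If $g\in\CS_W(K)$ with $W\ge W_\mu$ and $K\ge2$ moderate, and $\delta\le1$, then $g$ has a $\mu$-lift with error $\delta$ in $\CS_{WE_1}((K/\delta)^C)$.
\item Let $\mu'$ be admissible and supported in $[D_1,D]$, with $D\le ED_1$. Let $g^*$ be a $\mu$-lift of $g$ with error $\delta$, both being structured at window $W_\mu D$. Then $T_{\mu'}g^*$ is a $\mu$-lift of $T_{\mu'}g$ with error $\delta$.
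\item In particular, if $g,g^*$ are structured at window $W_\mu E$, then $\|g^*\|^2$, $\ip g{T_\mu g^*}$ and $\|T_\mu g\|^2$ agree up to $O(\delta(\|g\|+\delta))$.
\end{enumerate}
\end{lemma}

\begin{proof}
For arrays define the symmetric bilinear form
$$
[\by,\by']=\sum_{(e,d)=1}\ip{V_dy_e}{V_ey'_d}=\sum_d\ip{V_dy^{(d)}}{y'_d}.
$$
For a structured function $\phi$ we have $[\by,\phi]=\ip y\phi$.

Let $\by$ have window $W'$ and length $E$. Let $\psi$ be the point of $\CS_{W'}(M)$ nearest to $y$, with $M$ moderate, and put $\bx=\by-\psi$. Let $\by'$ have window $W'$, complexity $K'$ and length $D$, where $W'\ge L^{1/8}DE^{C_0}$. Use Lemma~\ref{L:basic} and Proposition~\ref{P:restrict}, with the measure proportional to $1/d$ on rough $d\le D$. This gives
\begin{equation}\label{E:weak}
|[\bx,\by']|\lesssim K'AM^{-c},
\end{equation}
where $A$ is moderate and depends only on $\by$. Also $[\bx,\psi]\ge0$ and $[\by,\psi]\ge0$. Suppose that $W'\ge W_\mu$ and take $\by'=\by$. Then
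$$
[\bx,\bx]\le[\bx,\by]\lesssim A'M^{-c},\qquad [\by,\by]\ge[\bx,\by]\gtrsim-A'M^{-c},
$$
with $A'$ moderate and independent of $M$. As $M$ is arbitrary, $[\by,\by]\gtrsim0$ for every array of length $E$ at window $W_\mu$. Hence the Cauchy--Schwarz inequality holds for such arrays, up to negligible errors.

Now take $\by=(\mu(e)g)_e$, so that $y=T_\mu^*g$. By the above, $|[\bx,\phi]|\lesssim(A'M^{-c})^{1/2}\|\phi\|$ for every $\phi$ structured at window $W_\mu$. So $\psi$ is a $\mu$-lift of $g$, with an error that is as small as we please when $M$ is large.

(1) Take $W'=WE_1$, and let $\psi$ have error $\delta/4$. It remains to lower its complexity. Let $g^*$ be the point of $\CS_{W'}(K_1)$ nearest to $\psi$, and put $x=\psi-g^*$. Then $\|x\|\ll K$ and $\cut x{W'}\lesssim CK^2/K_1$. Since $g\in\CS_{W'/e}(K)$ for $e\ge E_1$, Proposition~\ref{P:restrict} gives
$$
\|x\|^2\le\ip\psi x\lesssim\ip g{T_\mu x}+\tfrac\delta4\|x\|\lesssim K^CK_1^{-c}+\tfrac\delta4\|x\|.
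$$
So $\|x\|\le\delta/2$ if $K_1=(K/\delta)^C$.

(2) Take $W'=W_\mu D_1$. Given a test function $\phi$, apply \eqref{E:weak} to $\by'=(\mu'(d)\phi)_d$. Pairs with $(e,d)>1$ are negligible, so $\ip{T_{\mu'}\psi}\phi-\ip{T_{\mu'}g}{T_\mu\phi}$ is as small as we please for large $M$. By Lemma~\ref{L:iso}, $\|T_{\mu'}(\psi-g^*)\|\lesssim\|\psi-g^*\|$, and this exceeds $\delta$ by as little as we please.

(3) Test $g^*$ against itself, and test $T_\mu g^*$ against $g$.
\end{proof}

For the rest of this section $z\le P\le L^{1/k}$, $T=T_P$ and $N=2k^5$. Iterating Lemma~\ref{L:lift}(1) naively would raise the complexity to an exponentially large power. We avoid this by lifting many steps at once.

\begin{lemma}\label{L:chain}
Let $g_0\in\CS_W(K)$ with $W\ge L^{1/3}$ and $K\ge2$ moderate. Let $m=110N$ and $\delta=e^{-N^2}$. There are $g_j\in\CS_{WP^j}(K^{N^C})$, $j\le m$, such that $g_{j+1}$ is a $\pi_P$-lift of $g_j$ with error $\delta$.
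\end{lemma}

\begin{proof}
Put $\delta_0=4^{-m}\delta$. Given $g_0,\dots,g_j$, let $t=\max(1,\lfloor cj\rfloor)$ and $i=j+1-t$. Let $\mu$ be the $t$-fold convolution power of $\pi_P$. If $c$ is small then $W_\mu\le WP^i$, so we can let $g_{j+1}$ be a $\mu$-lift of $g_i$ with error $\delta_0$. The recursion has depth $O(\log m)$, which gives the bound on the complexity.

Let $g'$ be a $\pi_P$-lift of $g_j$ with error $\delta_0$, and put $\phi=g'-g_{j+1}$. Up to the errors of the lifts involved,
$$
\ip{g'}\phi,\quad\ip{g_j}{T\phi},\quad\dots,\quad\ip{g_i}{T^t\phi},\quad\ip{g_{j+1}}\phi
$$
all agree. So $g_{j+1}$ is a $\pi_P$-lift of $g_j$ with error at most $3\delta_0$ plus the sum of the earlier errors. This is at most $3\cdot2^j\delta_0\le\delta$.
\end{proof}

Define
$$
\CN(\Psi)=\sum_{t=0}^{N/2}(-1)^t\binom{N/2}t\|T^t\Psi\|^2.
$$

\begin{proposition}\label{P:filter}
Let $u\in\CS_W(K)$ with $W\ge L^{1/3}$, $K\ge2$ moderate and $\|u\|\le2$. There is $\Psi\in\CS_{W(P/C)^N}(K^{N^C})$ with
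$$
\|\Psi\|\ll2^N,\qquad\CN(\Psi)\le C4^{-N},\qquad\|u-T^N\Psi\|^2\ll\|u\|^2-\|Tu\|^2+2^{-N}.
$$
\end{proposition}

\begin{proof}
Take the chain of Lemma~\ref{L:chain} with $g_0=u$. In this proof $\approx$ means equality up to $O(C^N\delta)$. By Lemma~\ref{L:lift}(2), $T^ag_{b+1}$ is a lift of $T^ag_b$ for $a\le b$. So factors of $T$ can be moved across an inner product one at a time. For $b-a=b'-a'\ge0$ this gives
$$
\ip{T^ag_b}{T^{a'}g_{b'}}\approx\ip{g_b}{T^{a'}g_{b'+a}}\approx\|g_{a+b'}\|^2.
$$
Define a linear functional on polynomials by $\CM(y^j)=\|g_j\|^2$. For $A(y)=\sum A_iy^i$ put $A[b]=\sum A_iT^ig_{i+b}$. For the polynomials below, whose coefficients are $O(C^N)$, we get
$$
\|T^tA[b]\|^2\approx\CM(y^{t+b}A^2)\qquad(t\le b).
$$
Hence $\CM(A^2)\approx\|A[0]\|^2$ and $\CM(y(1-y)A^2)\approx\|A[1]\|^2-\|TA[1]\|^2\gtrsim0$.

By the Markov--Luk\'acs theorem, a polynomial of degree at most $102N$ that is non-negative on $[0,1]$ has the form $A^2+y(1-y)B^2$ with $\deg A,\deg B\le51N$. If it is $O(C^N)$ on $[0,1]$, then so are $A$ and $B$ on $[1/4,3/4]$, and their coefficients are $O(C^N)$. So $\CM$ respects inequalities on $[0,1]$ between such polynomials, up to $O(C^N\delta)$.

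Write $x=1-y$ and let
$$
A(y)=y^{49N}\sum_{i=0}^N\binom{50N+i-1}ix^i,\qquad\Psi=A[N].
$$
Then $y^NA$ is the probability of at most $N$ failures in $51N$ independent trials with failure probability $x$. By Markov's inequality, $(1-y^NA)^2\le1-y^NA\le51x$. Since $T^N\Psi=(y^NA)[0]$ and $\|g_1\|^2\approx\|Tu\|^2$, this gives the third estimate.

Next, $y\le(1-x/2)^2$, so
$$
A\le2^Ny^{49N}(1-x/2)^{-50N}\le2^Ne^{-24Nx}.
$$
Hence $A^2\le4^N$ and $x^{N/2}A^2\le4^N(96e)^{-N/2}\le4^{-N}$. Since $\|\Psi\|^2\approx\CM(y^NA^2)$ and $\CN(\Psi)\approx\CM(y^Nx^{N/2}A^2)$, the first two estimates follow.
\end{proof}

In the next lemma $T^N\Psi_i$ need not be structured at any window.

\begin{lemma}\label{L:sample}
Suppose that $X\ge L^{k^6}$. There are numbers $c_t=O(C^N)$ with the following property. If $\Psi_1,\Psi_2$ are structured at window $L(2P)^{N/2}$ and $\CN(\Psi_i)\le C4^{-N}$, then
$$
\ip{T^N\Psi_1}{T^N\Psi_2}=\sum_{t\le N/2}c_t\ip{T^t\Psi_1}{T^t\Psi_2}+O(2^{-N}).
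$$
Moreover $\CN(T_\mu\Psi_i)\lesssim\CN(\Psi_i)$ for admissible $\mu$ supported on $[1,L^{k^2}]$, provided that $T_\mu\Psi_i$ is structured at the same window.
\end{lemma}

\begin{proof}
Put $D_p=V_p-T$. With $p\sim\pi_P$ we have the pointwise identity
\begin{equation}\label{E:cov}
Tf\cdot Tf'=\E_p\,V_pf\cdot V_pf'-\E_p\,D_pf\cdot D_pf'.
\end{equation}
Write $D^j$ for a product of $j$ independent copies of $D_p$. For $j\le N/2$, \eqref{E:cov} and Lemma~\ref{L:iso} give
\begin{equation}\label{E:D}
\E\ip{D^j\Psi_1}{D^j\Psi_2}\doteq\sum_t(-1)^t\binom jt\ip{T^t\Psi_1}{T^t\Psi_2}.
\end{equation}
In particular $\CN(\Psi_i)\doteq\E\|D^{N/2}\Psi_i\|^2$. The last claim follows, since $T_\mu$ commutes with $D_p$.

Applying \eqref{E:cov} $N$ times gives
$$
\ip{T^N\Psi_1}{T^N\Psi_2}=\sum_{j=0}^N(-1)^j\binom Nj\E\ip{V_dD^j\Psi_1}{V_dD^j\Psi_2},
$$
where $d$ is a product of $N-j$ independent primes. The same $d$ appears on both sides, and $d\le X^{1/k}$. For $j\le N/2$ the second case of Lemma~\ref{L:iso} removes $V_d$, and \eqref{E:D} applies. For $j>N/2$ use the Cauchy--Schwarz inequality. The bound $\E_p\|D_pf\|^2\le\E_p\|V_pf\|^2$ holds for every $f$, and we apply it to $j-N/2$ of the factors. Lemma~\ref{L:iso} then bounds the expectation by $\max_i\CN(\Psi_i)$, up to a negligible error. These terms contribute $O(2^N4^{-N})$.
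\end{proof}

\section{Passing to longer intervals}

Put $\ve=(\log k)^{-1/4}$. Let $\pi_1$ and $\pi_2$ be the prime measures on the unions of the dyadic intervals contained in $(z,L^{1/k}]$ and in $(L^k,L^{k^2}]$ respectively. Both have $\CL\asymp\ve^{-4}$.

In this section $|G|,|G^+|\le\one_\CR$, and $\|V_pG^+-G\|\le\ve$ for all $p\le L^{1/k}$. By \eqref{E:TK} and Lemma~\ref{L:iso}, if $\phi$ is structured at window $L^{1/3}$ and $\|\phi\|\ll1$, then
\begin{equation}\label{E:down}
\ip\phi{G^+}=\E_{p\sim\pi_1}\ip{V_p\phi}{V_pG^+}+O(\ve)=\ip{T_{\pi_1}\phi}G+O(\ve).
\end{equation}

\begin{lemma}\label{L:u}
Let $C_1$ be a large constant. There are $L'\in[L^{1/2},L^{1-1/k}]$, a moderate $K\ge1/\ve$ that is bounded if $k$ is, and $u\in\CS_{L'L^{1/k}}(K)$ supported in $\CR$ with $\|u\|\le2$, such that
\begin{equation}\label{E:flat}
\ip{G-u}\phi\ll\ve\quad\text{whenever }\phi\in\CS_{L'}(K^{C_1})\text{ and }\|\phi\|\ll1.
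\end{equation}
Moreover $\|u\|^2-\|T_Pu\|^2\le C\ve$ for some $P\in[z,L^{1/k}]$.
\end{lemma}

\begin{proof}
Let $L_i=L^{1-i/k}$, $K_0=1/\ve$ and $K_{i+1}=2K_i^{C_1}$. For $i\le\ve^{-2}+1$ these $K_i$ are moderate, since $\ve^{-2}\le(\log\log L)^{1/2}$. The classes $\CS_{L_i}(K_i)$ increase. So for some $i\le\ve^{-2}$ the squared distance from $G$ drops by $O(\ve^2)$ between steps $i$ and $i+1$. Let $u$ be the nearest point at step $i$, and put $K=K_i$, $L'=L_{i+1}$. Comparing $u$ with $u\pm\ve\phi$ gives \eqref{E:flat}.

Write $S=T_{\pi_1}$. Let $u^*\in\CS_{L_i}(K^{C_1})$ be a $\pi_1$-lift of $u$ with error $\ve^2$. By \eqref{E:noise} and Lemma~\ref{L:lift}(3), $\|S^*u-u^*\|\ll\ve$. So the quantities
$$
\|u\|^2,\quad\ip uG,\quad\ip{S^*u}{G^+},\quad\ip{u^*}{G^+},\quad\ip{Su^*}G,\quad\ip{Su^*}u,\quad\|Su\|^2
$$
agree up to $O(\ve)$, by \eqref{E:flat}, \eqref{E:down} and Lemma~\ref{L:lift}(3). Since $S$ is an average of operators $T_P$, one of these satisfies the last claim.
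\end{proof}

\begin{proposition}\label{P:round}
Suppose that $X\ge L^{k^6}$ and that $\|V_pG^+-G\|\le\ve$ for all $p\le L^{k^2}$. Then there is $W\in[L^k,L^{k^3}]$ such that
$$
\gow GL\le\gow{G^+}W+C(\log k)^{-c}.
$$
\end{proposition}

Since this holds along every sequence of parameters, it holds uniformly for all sufficiently large $L$.

\begin{proof}
Take $u,P$ from Lemma~\ref{L:u} and $\Psi$ from Proposition~\ref{P:filter}. Put $T=T_P$, $u'=T^N\Psi$ and $R=T_{\pi_2}$. Then $\|u-u'\|\ll\ve^{1/2}$.

\smallskip
\emph{Step 1: lifting by large primes.} Since $P^{N/2}\ge L^{k^3}$, every $T^t\Psi$ with $t\le N/2$ is structured at window $L^{k^3}$. For each dyadic interval $(Q,2Q]$ in the support of $\pi_2$, let $\Psi_Q$ be a $\pi_Q$-lift of $\Psi$ with error $\delta=e^{-N^2}$. Let $\Psi^*$ be the average of the $\Psi_Q$ with the weights given by $\pi_2$. It is a $\pi_2$-lift of $\Psi$. Put $\Theta_Q=T^N\Psi_Q$ and $\Theta=T^N\Psi^*$.

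By Lemma~\ref{L:lift}(2) and (3), for $t\le N/2$ the numbers
$$
\|T^t\Psi^*\|^2,\qquad\ip{T^t\Psi}{T^tR\Psi^*},\qquad\|T^tR\Psi\|^2
$$
agree up to $O(C^N\delta)$. In particular $\CN(\Psi^*)=\CN(R\Psi)+O(C^N\delta)$. So Lemma~\ref{L:sample} applies to $\Psi$, $R\Psi$, $\Psi^*$ and $R\Psi^*$. It shows that $\|\Theta\|^2$, $\ip{u'}{R\Theta}$ and $\|Ru'\|^2$ agree up to $O(2^{-N})$. Together with \eqref{E:noise} this gives
$$
\|R^*u'-\Theta\|\ll\ve.
$$
Therefore $\|u\|^2$, $\ip{u'}G$, $\ip{R^*u'}{G^+}$ and $\ip\Theta{G^+}$ agree up to $O(\ve^{1/2})$. Fix $Q$ with
\begin{equation}\label{E:Q}
\ip{\Theta_Q}{G^+}\ge\|u\|^2-C\ve^{1/2},
\end{equation}
and put $W=2QL'$. Since $C^N\le L^{1/k}$, the function $\Theta_Q$ is structured at window $W$.

\smallskip
\emph{Step 2: removing the filter.} Let $\psi$ be the point of $\CS_W(M)$ nearest to $G^+$, with $M$ moderate and so large that $|\ip{\Theta_Q}{G^+-\psi}|\le\ve$. Let $\psi=\psi_0,\psi_1,\dots,\psi_N$ be a chain as in Lemma~\ref{L:chain}. By Lemma~\ref{L:lift}(2), $T_Q\psi_{j+1}$ is a $\pi_P$-lift of $T_Q\psi_j$. So
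$$
\ip{\Theta_Q}\psi,\qquad\ip{\Psi_Q}{\psi_N},\qquad\ip\Psi{T_Q\psi_N},\qquad\ip{u'}{T_Q\psi}
$$
agree up to $O(C^N\delta)$. By \eqref{E:Q}, $\ip u{T_Q\psi}\ge\|u\|^2-C\ve^{1/2}$.

Let $v$ be the point of $\CS_W(K^{C_1})$ nearest to $G^+$. We may assume that $M\ge K^{C_1}$, so $\cut{\psi-v}W\ll K^{-C_1}$. For $p\in(Q,2Q]$ we have $W/p\in[L',2L']$, so $u\in\CS_{W/p}(K)$. Proposition~\ref{P:restrict} gives $\ip u{T_Q(\psi-v)}\ll K^{1-cC_1}\le\ve$. Hence
$$
\ip u{T_Qv}\ge\|u\|^2-C\ve^{1/2}.
$$
On the other hand, \eqref{E:down} and \eqref{E:flat} give
$$
\|v\|^2\le\ip v{G^+}=\ip{T_{\pi_1}v}u+O(\ve),
$$
so $\|v\|^2\le\|u\|^2+C\ve$. With Lemma~\ref{L:iso} we conclude that
\begin{equation}\label{E:vu}
\E_{p\sim\pi_Q}\|V_pv-u\|^2\ll\ve^{1/2}.
\end{equation}

\smallskip
\emph{Step 3: comparing the norms.} Let $b$ be given by Lemma~\ref{L:basic}(3) for $G^+$, $W$ and $\ve$. It is structured, and $\cut{v-b}W\ll\ve$. By Proposition~\ref{P:restrict}, $\E_p\cut{V_p(v-b)}{W/p}\ll\ve^c$. By \eqref{E:flat}, $\cut{G-u}{W/p}\ll\ve$. Combining these with \eqref{E:vu} gives $\E_p\cut{G-V_pb}{W/p}\ll\ve^c$.

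Now $G$, $G^+$ and $b$ are bounded by $1$. Using \eqref{E:norms}, and Proposition~\ref{P:equi} for the second step, we get
$$
\E_p\gow G{W/p}\le\E_p\gow{V_pb}{W/p}+C\ve^c\le\gow bW+C\ve^c\le\gow{G^+}W+C\ve^c.
$$
Since $W/p\le2L^{1-1/k}$, the second bound in \eqref{E:norms} completes the proof.
\end{proof}

\section{Local uniformity of blind functions}\label{S:long}

Fix $0<\tau<\theta/3$ with $\theta\le1/10$, and let $F\colon\N\to[-1,1]$ be $X^\theta$-blind. Write $F(n)=F^\circ(j,n')$, where $j$ is the number of prime factors of $n$ up to $X^\theta$ and $n'$ is the product of the other prime factors. Set $F^\circ=0$ for $j<0$, and define $F_t(n)=F^\circ(j+t,n')$. Then $F_0=F$, and $V_pF_{t-1}=F_t$ for $p\le X^\theta$. Put
$$
\CL_\tau=\log\frac\theta\tau,\qquad\kappa(x)=\frac{\one_{(X^\tau,X^\theta]}(x)}{\CL_\tau\log x},\qquad\beta(x)=\sum_m\frac{F(m)}m\kappa(x/m).
$$
For $x\ge X^{1/2}$ and $s\ge1$ we have $|\beta(x)|\le1+o(1)$ and $|\beta(sx)-\beta(x)|\ll_\tau\log(2s)/\log X$. So the functions $G_t=\frac13(F_t-\beta)\one_\CR$ satisfy
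\begin{equation}\label{E:Gt}
\|V_pG_{t-1}-G_t\|\ll_\tau(\log p/\log X)^{1/2}\qquad(p\le X^\theta).
\end{equation}
In this section $o(1)$ refers to $X\to\infty$ and is uniform in $F$.

\subsection{Intervals of polynomial length}
Call $\Xi$ \emph{simple} if $\Xi(n)=\xi(n,a(n))$, where for some $M=(\log X)^{O(1)}$ the number $a(n)$ is the part of $n$ composed of primes up to $M$, the function $\xi$ is bounded, and $\xi$ is $M$-Lipschitz in the logarithm of its first variable.

\begin{lemma}\label{L:one}
If $\Xi$ is simple and $|t|\le(\log\log X)^{1/4}$, then $\ip{G_t}\Xi\ll\|\Xi\one_\CR\|\CL_\tau^{-1/2}+o(1)$.
\end{lemma}

\begin{proof}
We may assume that $\xi(\cdot,a)$ is supported in $\CR$. Let $\varrho=\prod_{p\le M}(1-1/p)$, let $\sum'$ run over integers free of primes up to $M$, and put
$$
\gamma_t(x)=\frac1\varrho{\sum_m}'\,\frac{F_t(m)}m\kappa(x/m)\qquad(x\ge X^{1/2}).
$$
By the fundamental lemma of sieve theory the weights here have total mass $1+o(1)$. Replacing $x$ by $x/s$, for $s\le\exp(2\sqrt{\log X})$, changes them by $O_\tau((\log X)^{-1/2})$ in total variation. The substitutions $m\mapsto pm$ and $m\mapsto pp'm$ therefore yield the Tur\'an--Kubilius inequality for these weights and the primes in $(M,\exp\sqrt{\log X}]$. It gives $\gamma_t(x)=\gamma_{t+1}(x)+O_\tau((\log\log X)^{-1/2})$.

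Give each $a$ composed of primes up to $M$ the probability $\varrho/a$. Outside a set of probability $o(1)$ we have $a\le\exp\sqrt{\log X}$ and $\Omega(a)\le(\log\log X)^{1/4}$. For such $a$,
$$
\gamma_{t+1+\Omega(a)}(x/a)=\gamma_0(x)+o(1).
$$
Since $\beta(x)=\sum_a\frac\varrho a\gamma_{\Omega(a)}(x/a)$, the same argument gives $\gamma_0(x)=\beta(x)+o(1)$.

Let $\pi$ be the prime measure on $(X^\tau,X^\theta]$. By \eqref{E:TK}, $\ip{F_t}\Xi=\ip{F_{t+1}}{T_\pi\Xi}+O(\|\Xi\|\CL_\tau^{-1/2})$. By the prime number theorem, $T_\pi\Xi(n)=\int\xi(x,a(n))\kappa(x/n)\frac{dx}x+o(1)$. Thus
$$
\ip{F_{t+1}}{T_\pi\Xi}=\frac1{\log X}\sum_a\frac\varrho a\int\xi(x,a)\gamma_{t+1+\Omega(a)}(x/a)\frac{dx}x+o(1)=\ip\beta\Xi+o(1),
$$
where the last step uses the fundamental lemma once more.
\end{proof}

\begin{lemma}\label{L:typeII}
Let $I\subset[Y,2Y]$ be an interval with $Y/X^3\le|I|$ and $Y\le X^{O(1)}$. Let $\Phi$ be a nilsequence of degree at most $r$, bounded dimension and size at most $M=(\log X)^{O(1)}$. Then on $I$ we have $\Phi=\Phi_1+\Phi_2$, where for some $M'=M^{O(1)}$ and $C=C(r)$:
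\begin{enumerate}
\item $\Phi_1=\sum_{q\le M'}\sum_{a\bmod q}\one_{a+q\Z}\,\psi_{q,a}$, where each $\psi_{q,a}$ is a step function bounded by $M'$ with at most $X^C$ jumps;
\item $|\sum_{dm\in I}\alpha(d)\alpha'(m)\Phi_2(dm)|\le|I|/M$ whenever $|\alpha|,|\alpha'|\le1$ and $\alpha$ is supported in $[D,2D]$ with $X^C\le D\le Y/X^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We induct on the step, allowing $|I|\ge Y/R$ for a fixed power $R\ge X$ of $X$. Below $M'$ denotes various powers of $M$. Decompose $\Phi$ by Theorem~\ref{T:Leng}(a). Uniformly small errors go into $\Phi_2$, as do the components whose bilinear sums are all at most $|I|/M'$.

Consider another component $F(g(n)\Gamma)$, with frequency $\xi\ne0$. Cover the pairs $(d,m)$ by boxes whose sides have relative length $R^{-2}$. Boxes meeting the boundary of $\{dm\in I\}$ contribute $O(|I|/R)$. So the bilinear average is at least $1/M'$ on some interior box $(D_0+[H_1])\times(N_0+[H_2])$. Two applications of the Cauchy--Schwarz inequality remove $\alpha$ and $\alpha'$. We obtain a large average of a nilsequence on $G^4$, with orbit $(g(d_am_b))_{a,b\in\{0,1\}}$ and frequency $(\xi,-\xi,-\xi,\xi)$.

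Apply Theorem~\ref{T:Leng}(b), and let $\eta_i$ be the components on the first factor of the characters it gives. Then $\xi$ annihilates the commutators of $s$ elements of $\bigcap\ker\eta_i$. Monomials involving both $d_0$ and $m_0$ come only from $\eta_i\circ g(d_0m_0)$. Hence the coefficient of $a^jb^j$, $j\ge1$, in $\eta_i\circ g((D_0+a)(N_0+b))$ is within $M'(H_1H_2)^{-j}\le R^{5j}Y^{-j}$ of a rational with bounded denominator.

Write $\eta_i\circ g(n)=\sum_j\lambda_j(n-D_0N_0)^j$. For the top degree $j$ this coefficient is $\lambda_j$. After clearing the denominator and removing an integer, $\lambda_j\ll R^CY^{-j}$. The term of degree $j$ then contributes $O(R^CY^{-j'})$ to the coefficient of $a^{j'}b^{j'}$ for $j'<j$. By descending induction, $\|q\lambda_j\|_{\mathbb R/\Z}\ll R^CY^{-j}$ for all $j\ge1$, with $q$ bounded. So $q\eta_i\circ g$ has bounded $C^\infty$-norm on every subinterval of $I$ of length $Y/R^{C'}$.

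Apply Theorem~\ref{T:Leng}(c) on these subintervals, and then the induction hypothesis on each cell with a larger value of $M$. The indicator of a residue class modulo $q$ costs a factor $q^2$ in (2). There are at most $r$ stages, and at the last one the nilsequences are constant.
\end{proof}

\begin{proposition}\label{P:poly}
Let $\sigma>0$ be fixed, let $X^\sigma\le L\le X^{1/10}$, and let $|t|\le(\log\log X)^{1/4}$. Then $\gow{G_t}L\ll\CL_\tau^{-c}+o(1)$.
\end{proposition}

\begin{proof}
Let $k\ge1/\sigma$ be a large constant. By \eqref{E:Gt}, Lemma~\ref{L:u} applies to $G=G_t$ and $G^+=G_{t-1}$. Take $u$ and $P$ from it and $\Psi$ from Proposition~\ref{P:filter}, so that $\|u-T^N\Psi\|\ll\ve^{1/2}$. Here $\Psi$ has bounded complexity and is supported within a bounded factor of $[XP^N,X^2P^N]$. Its window is at least $L^{1/4}(2P)^N$. Also $P\ge X^{1/k^3}$ and $P^{N/2}\ge X^{k^2}$.

By Lemma~\ref{L:approx} there is $\Psi'$ with $\|\Psi-\Psi'\|\le\ve$ which is a nilsequence of bounded dimension and size on each window of a partition. The proof of Proposition~\ref{P:equi} applies to $\Psi-\Psi'$, since $\Psi'$ needs no approximation. It gives $\|T^N(\Psi-\Psi')\|\lesssim\ve$.

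Decompose $\Psi'=\Psi_1+\Psi_2$ on each window by Lemma~\ref{L:typeII}, with $M$ a large power of $\log X$. For $|f|\le1$ we have $\ip{T^N\Psi_2}f=\ip{T^{N/2}\Psi_2}{(T^*)^{N/2}f}$. This is a sum of bilinear forms as in (2). Its weights are bounded by a fixed power of $\log X$, because the integers involved have boundedly many prime factors in $(P,2P]$. Hence $\E^*|T^N\Psi_2|=o(1)$.

To evaluate $T^N\Psi_1$, let $\mu$ be the $N$-fold convolution power of $\pi_P$. Let $\tilde\mu$ be the same power of the probability measure $\tilde\pi$ proportional to $dx/(x\log x)$ on $(P,2P]$. We claim that for fixed $A$, for $q\le(\log X)^A$ and $(b,q)=1$, and for any interval $J$ of logarithmic length $\lambda$,
\begin{equation}\label{E:PNT}
\mu(J\cap(b+q\Z))=\frac{\tilde\mu(J)}{|(\Z/q\Z)^\times|}+O\big((\lambda+X^{-C})(\log X)^{-A}\big).
\end{equation}
Indeed, let $\chi$ be a character modulo $q$ and let $|y|\le X^{C+1}$. By the Vinogradov--Korobov region and Siegel's theorem \cite{IK}, $\E_{p\sim\pi_P}\chi(p)p^{iy}$ differs from $\one_{\chi=\chi_0}\int x^{iy}d\tilde\pi$ by less than any power of $1/\log X$. By the mean value theorem for Dirichlet polynomials, the $(N-1)$-th power of its modulus has integral $(\log X)^{O(1)}$ over this range, since $P^{N/2-1}\ge X^{C+1}$. So the Mellin transforms of $\chi\mu$ and $\one_{\chi=\chi_0}\tilde\mu$ differ in $L^1$ on this range by less than any power of $1/\log X$. Majorizing and minorizing $\one_J$ by Beurling--Selberg functions gives \eqref{E:PNT}.

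Summing \eqref{E:PNT} over the steps of the functions $\psi_{q,a}$, we get
$$
T^N\Psi_1(n)=\sum_{q,a}\mathbb P_{b\in(\Z/q\Z)^\times}(bn\equiv a)\int\psi_{q,a}(xn)\,d\tilde\mu(x)+o(1).
$$
The probability depends on $n$ only through $(n,q)$. The integral is $(\log X)^{O(1)}$-Lipschitz in $\log n$. Since $T^N\Psi'$ is bounded, truncating the real part of this sum gives a simple $\Xi$ with $\|T^N\Psi'-\Xi\|=o(1)$. By Lemma~\ref{L:one},
$$
\|u\|^2\le\ip u{G_t}\ll\CL_\tau^{-1/2}+\ve^{1/2}+o(1).
$$
Finally $\cut{G_t}L\ll\|u\|+\ve$ by \eqref{E:flat}. Use \eqref{E:norms} and take $k$ large.
\end{proof}

\subsection{Intervals of bounded length}

\begin{theorem}\label{T:local}
For $t\in\{0,-1\}$ we have
$$
\limsup_{H\to\infty}\ \limsup_{X\to\infty}\ \sup_F\ \gow{G_t}H\ll\CL_\tau^{-c}.
$$
\end{theorem}

\begin{proof}
Let $k_*$ be a constant that is large in terms of $\tau$ and $\theta$. Start with $L_0=H$. Given $L_j$, put
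$$
k_j=\big\lfloor\min\big(k(L_j),(\log X/\log L_j)^{1/6}\big)\big\rfloor.
$$
While $k_j\ge k_*$, Proposition~\ref{P:round} applies by \eqref{E:Gt}. It gives $L_{j+1}\in[L_j^{k_j},L_j^{k_j^3}]$ with
$$
\gow{G_{t-j}}{L_j}\le\gow{G_{t-j-1}}{L_{j+1}}+C(\log k_j)^{-c}.
$$

Write $\ell_j=\log\log L_j$, so that $\ell_{j+1}\ge\ell_j+\log k_j$. Consider the steps at which the first term in the minimum is the smaller one. Each range $\ell_j\in[\ell,2\ell]$ contains $O(\log\ell)$ of them, and each loses $O((\ell/\log\ell)^{-c})$. Their total loss tends to $0$ as $H\to\infty$. At each of the other steps, $\log\log X-\ell_j$ is at most $7\log k_j$, so it is multiplied by at most $6/7$. The total loss of these steps is $O((\log k_*)^{-c})$.

The process stops after $O((\log\log\log X)^2)$ steps, at a length between $X^{1/k_*^6}$ and $X^{1/10}$. Apply Proposition~\ref{P:poly} there, and let $k_*\to\infty$.
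\end{proof}

\section{Proof of the main results}

We use the following consequence of \cite{FHK,WZ} and \cite{HK}. Let $(Z,\nu,T)$ be a system, let $h_1,\dots,h_m$ be distinct, and let $f_j\in L^\infty(\nu)$. If all Host--Kra seminorms of some $f_j$ vanish, then
\begin{equation}\label{E:primes}
\lim_{P\to\infty}\E_{P<p\le2P}\int\prod_jT^{ph_j}f_j\,d\nu=0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We may assume that the $F_j$ are real, that $\theta\le1/10$, and that $N$ ranges over $\CR=(X,X^2]$. Indeed, all but a small logarithmic proportion of $[1,X]$ is covered by boundedly many intervals $(X^{2^{-i-1}},X^{2^{-i}}]$.

Suppose that the conclusion fails along a sequence of $X$ and of functions $F_j$. Write $F_j^+$ for $(F_j)_{-1}$. Let $\beta_{j,\tau}$, $1/\tau\in\N$, be the means defined in Section~\ref{S:long}. Choose $n\in\CR$ with logarithmic weights. Pass to a subsequence along which the joint law of the residues of $n$ and of all shifts of $F_j,F_j^+,\beta_{j,\tau}$ converges. This gives a system $(Z,\nu,T)$. We keep the same names for the limiting functions, and write $\mathbf n\in\widehat\Z$ for the residue coordinate.

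The functions $\beta_{j,\tau}$ are $T$-invariant. The $r$-th Host--Kra seminorm is the limit of the $U(H)$-norms as $H\to\infty$. So by Theorem~\ref{T:local}, every seminorm of $F_j-\beta_{j,\tau}$ and of $F_j^+-\beta_{j,\tau}$ tends to $0$ with $\tau$. Hence $\beta_{j,\tau}$ converges in $L^2$ to $b_j:=\E(F_j|\mathcal I_T)$, and all seminorms of $F_j^+-b_j$ vanish.

Let $\gamma$ be a polynomial in the $\beta_{j,\tau}$. For every prime $p$, the substitution $n\mapsto pn$ gives
\begin{equation}\label{E:dil}
\int\gamma\prod_jT^{h_j}F_j\,d\nu=\int p\one_{p|\mathbf n}\,\gamma\prod_jT^{ph_j}F_j^+\,d\nu.
\end{equation}
We remove the weight $p\one_{p|\mathbf n}$ by the entropy decrement argument, in the form given in \cite{TT1}. Round $\gamma$ and the $F_j^+$ to finitely many values, with error at most $\eta$. Let $\mathbf X_i$ list the rounded values at the times up to $2^{i+1}(1+\max h_j)$. Let $\mathbf Y_i$ list the residues of $\mathbf n$ modulo the primes in $(2^i,2^{i+1}]$. By stationarity,
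$$
H(\mathbf X_{i+1}|\mathbf Y_{\le i})\le2H(\mathbf X_i|\mathbf Y_{\le i})=2H(\mathbf X_i|\mathbf Y_{<i})-2I(\mathbf X_i:\mathbf Y_i|\mathbf Y_{<i}).
$$
As $\mathbf Y_i$ is independent of $\mathbf Y_{<i}$, it follows that $\sum_i2^{-i}I(\mathbf X_i:\mathbf Y_i)<\infty$. So $I(\mathbf X_i:\mathbf Y_i)=o(2^i/i)$ along a subsequence.

Let $\Phi_p$ be the rounded version of $\gamma\prod_jT^{ph_j}F_j^+$, and consider
$$
\E_{2^i<p\le2^{i+1}}\ \E_{s\le2^i}\,(p\one_{p|\mathbf n+s}-1)\,T^s\Phi_p.
$$
This is a function of $\mathbf X_i$ and $\mathbf Y_i$. If $\mathbf X_i$ is frozen and $\mathbf Y_i$ is uniform, it is an average of $\gg2^i/i$ independent, bounded, centered variables. By Hoeffding's lemma and the variational formula for relative entropy, its integral is $O((i2^{-i}I(\mathbf X_i:\mathbf Y_i))^{1/2})$. This tends to $0$ along the subsequence. By stationarity, the integral equals the average over $p$ of $\int(p\one_{p|\mathbf n}-1)\Phi_p\,d\nu$. Combining this with \eqref{E:dil} and \eqref{E:primes}, and letting $\eta\to0$, we get
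$$
\int\gamma\prod_jT^{h_j}F_j\,d\nu=\int\gamma\prod_jb_j\,d\nu.
$$

This identity holds for any list of the $F_j$, with repetitions allowed, and any distinct shifts. By approximation it holds for $\gamma=\prod b_j$. Expanding the square, we deduce that
$$
\E_{h\le H}\prod_jT^{qh+h_j}F_j\to\prod_jb_j\quad\text{in }L^2(\nu)\text{ as }H\to\infty.
$$
Return to the integers, and put $A_H(n)=\E_{h\le H}\prod_jF_j(n+qh+h_j)$. We have shown that $\E^*\one_\CR|A_H-\prod_j\beta_{j,\tau}|$ is as small as we please if $H$ is large, $\tau$ is small, and then $X$ is large.

Now $\E_{n\le N}\prod_jF_j(qn+h_j)=\E_{n\le N}A_H(qn)+O(H/N)$. Also $\beta_{j,\tau}(qn)=\beta_{j,\tau}(N)+o(1)$ for $N/\log X\le n\le N$. Interchanging the sums over $n$ and $N$ shows that $\E_{n\le N}\prod_jF_j(qn+h_j)$ is close to $\prod_j\beta_{j,\tau}(N)$ in logarithmic mean over $N\in\CR$. The same argument with one function and $q=1$ shows that $\E_{n\le N}F_j(n)$ is close to $\beta_{j,\tau}(N)$. This is a contradiction.
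\end{proof}

We shall use that logarithmic averages of a bounded sequence and of its Ces\`aro means over the same range $(X^{u},X^{u'}]$ differ by $o(1)$.

\begin{proof}[Proof of Corollary~\ref{C:P}]
The indicator of $P^+(n)\le X^b$ is $X^b$-blind. By Theorem~\ref{T:main} and Dickman's theorem, the logarithmic average over $(X^u,X^{u'}]$ of $\prod_j\one_{P^+(n+j)\le X^{b_j}}$ tends to the mean of $\prod_j\rho(v/b_j)$ over $v\in[u,u']$. Take $b_j=a_ju$ and $b_j=a_ju'$ on a fine partition of $(0,1]$ to get the first claim. So the numbers $\log P^+(n+j)/\log n$ are asymptotically independent with a common continuous law. This gives the second claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:F}]
For $\phi_j\in C(\U)$ the functions $\phi_j(g(S^{\Omega(n)}y))$ are, after scaling, blind at every level. By \cite{BR} their Ces\`aro means tend to $\int\phi_j\circ g\,d\nu$. By Theorem~\ref{T:main}, each of their correlations tends to the product of these integrals along a set of scales of logarithmic density $1$. A diagonal argument over a countable dense family gives a single such set.
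\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:T}]
Apply Theorem~\ref{T:main} to $F_j(n)=f_j(S_j^{\Omega(n)}y)$ for each $y$. As the theorem is uniform, it suffices to note that $\E_{n\le N}S_j^{\Omega(n)}f_j\to\E(f_j|\mathcal I_{S_j})$ in $L^2(\nu)$. This follows from the spectral theorem and from \cite{BR} applied to rotations. The lower bound follows from \cite[Lemma~1.6]{Chu}, as in \cite{F}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BR} V.~Bergelson, F.~Richter, Dynamical generalizations of the prime number theorem and disjointness of additive and multiplicative semigroup actions, Duke Math. J. 171 (2022).
\bibitem{CR} D.~Charamaras, F.~Richter, Asymptotic independence of $\Omega(n)$ and $\Omega(n+1)$ along logarithmic averages, arXiv:2412.17583.
\bibitem{Chu} Q.~Chu, Multiple recurrence for two commuting transformations, Ergodic Theory Dynam. Systems 31 (2011).
\bibitem{DD} J.-M.~De Koninck, N.~Doyon, On the distance between smooth numbers, Integers 11 (2011).
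\bibitem{EP} P.~Erd\H os, C.~Pomerance, On the largest prime factors of $n$ and $n+1$, Aequationes Math. 17 (1978).
\bibitem{F} N.~Frantzikinakis, Furstenberg systems of Hardy field sequences and applications, J. Anal. Math. 147 (2022).
\bibitem{FH} N.~Frantzikinakis, B.~Host, The logarithmic Sarnak conjecture for ergodic weights, Ann. of Math. 187 (2018).
\bibitem{FHK} N.~Frantzikinakis, B.~Host, B.~Kra, The polynomial multidimensional Szemer\'edi theorem along shifted primes, Israel J. Math. 194 (2013).
\bibitem{Go} W.~T.~Gowers, Decompositions, approximate structure, transference, and the Hahn--Banach theorem, Bull. Lond. Math. Soc. 42 (2010).
\bibitem{GT} B.~Green, T.~Tao, The M\"obius function is strongly orthogonal to nilsequences, Ann. of Math. 175 (2012).
\bibitem{HK} B.~Host, B.~Kra, Nonconventional ergodic averages and nilmanifolds, Ann. of Math. 161 (2005).
\bibitem{IK} H.~Iwaniec, E.~Kowalski, Analytic Number Theory, Amer. Math. Soc., 2004.
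\bibitem{Le} J.~Leng, Efficient equidistribution of nilsequences, arXiv:2312.10772.
\bibitem{LSS} J.~Leng, A.~Sah, M.~Sawhney, Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm, arXiv:2402.17994.
\bibitem{Li} J.~D.~Lichtman, Improved bounds for the binary Chowla conjecture, arXiv:2611.28392.
\bibitem{MR} K.~Matom\"aki, M.~Radziwi\l\l, Multiplicative functions in short intervals, Ann. of Math. 183 (2016).
\bibitem{MRT} K.~Matom\"aki, M.~Radziwi\l\l, T.~Tao, Fourier uniformity of bounded multiplicative functions in short intervals on average, Invent. Math. 220 (2020).
\bibitem{MRTTZ} K.~Matom\"aki, M.~Radziwi\l\l, T.~Tao, J.~Ter\"av\"ainen, T.~Ziegler, Higher uniformity of bounded multiplicative functions in short intervals on average, Ann. of Math. 197 (2023).
\bibitem{MSTT} K.~Matom\"aki, X.~Shao, T.~Tao, J.~Ter\"av\"ainen, Higher uniformity of arithmetic functions in short intervals I, Forum Math. Pi 11 (2023).
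\bibitem{OAI} OpenAI, Ordinary two-point correlations of multiplicative functions, preprint, 2026.
\bibitem{Pi} C.~Pilatte, Improved bounds for the Fourier uniformity conjecture, arXiv:2604.26564.
\bibitem{T1} T.~Tao, The logarithmically averaged Chowla and Elliott conjectures for two-point correlations, Forum Math. Pi 4 (2016).
\bibitem{T2} T.~Tao, Equivalence of the logarithmically averaged Chowla and Sarnak conjectures, arXiv:1605.04628.
\bibitem{TT1} T.~Tao, J.~Ter\"av\"ainen, Odd order cases of the logarithmically averaged Chowla conjecture, J. Th\'eor. Nombres Bordeaux 30 (2018).
\bibitem{TT2} T.~Tao, J.~Ter\"av\"ainen, The structure of correlations of multiplicative functions at almost all scales, Algebra Number Theory 13 (2019).
\bibitem{TT3} T.~Tao, J.~Ter\"av\"ainen, Value patterns of multiplicative functions and related sequences, Forum Math. Sigma 7 (2019).
\bibitem{Te} J.~Ter\"av\"ainen, On binary correlations of multiplicative functions, Forum Math. Sigma 6 (2018).
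\bibitem{W1} M.~Walsh, Phase relations and pyramids, arXiv:2304.09792.
\bibitem{W2} M.~Walsh, Stability under scaling in the local phases of multiplicative functions, arXiv:2310.07873.
\bibitem{Wg} B.~Wang, Two averaged dynamical generalizations of Chowla's conjecture, arXiv:2608.16108.
\bibitem{WY} B.~Wang, S.~Yi, Dynamical generalizations of the two-point Chowla conjecture, arXiv:2610.16394.
\bibitem{WZ} T.~Wooley, T.~Ziegler, Multiple recurrence and convergence along the primes, Amer. J. Math. 134 (2012).
\end{thebibliography}

\end{document}
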